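# A proof of the arc–Floer conjecture, and its extension to non-isolated singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fixed point Floer cohomology of the $m$-th iterate of the Milnor monodromy is isomorphic, over $\mathbb Z$, to the compactly supported cohomology of the $m$-th restricted contact locus. The proof uses no resolution of singularities and also applies to non-isolated singularities.

## 1. Introduction

Let $f:(\mathbb C^{n+1},0)\to(\mathbb C,0)$ be a nonconstant holomorphic germ, with $n\ge1$. For $m\ge1$, its restricted contact locus is
$$\mathcal X_m=\{j=j_1z+\dots+j_mz^m:\ j_k\in\mathbb C^{n+1},\ f(j(z))\equiv z^m \bmod z^{m+1}\}.$$
If the singularity is isolated, the Milnor fibre is a Liouville domain, and the monodromy $\phi$ has Floer cohomology groups $HF^*(\phi^m,+)$.

### Previous results

- Denef and Loeser [DL] showed that $\chi(\mathcal X_m)$ is the Lefschetz number of $\phi^m$. Seidel then asked how $\mathcal X_m$ is related to $HF^*(\phi^m,+)$.
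- McLean [M1] constructed a spectral sequence converging to $HF^*(\phi^m,+)$ from a log resolution. He deduced that the multiplicity and the log canonical threshold are invariants of the embedded contact type of the link.
- Fernández de Bobadilla and Pełka [FP] generalized this spectral sequence and proved that $\mu$-constant families are equimultiple.
- Budur, Fernández de Bobadilla, Lê and Nguyen [BBLN] found a spectral sequence with the same first page converging to $H^*_c(\mathcal X_m)$. They conjectured that the two limits agree. This is the *arc–Floer conjecture*.

The conjecture has been proved when $m$ is the multiplicity [BBLN], for plane curves [BL], and for semihomogeneous germs under restrictions on the degree [LH]. McLean announced an approach to the isolated case in lectures [M2], as work in progress, using a jet-space PSS map and a filtration argument. I know of no written proof, and the statement is still treated as a conjecture in [Bu].

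### New results

**Theorem A.** For every isolated hypersurface singularity, every $m\ge1$ and every $k$,
$$HF^k(\phi^m,+)\cong H_c^{\,k+n(2m+1)}(\mathcal X_m;\mathbb Z).$$

We use the usual coherent orientations and the grading given by $dx_0\wedge\dots\wedge dx_n/df$, which agrees with [LH]. Multiplying this form by $f$ lowers degrees by $2m$ and gives the degrees of [M1].

In §2 we define groups $HF^*(f,B,m)$ for any *admissible* ball $B$, with no assumption on the singularities of $f$. Let $\mathcal X_m(B)$ be the set of polynomials $j=j_0+\dots+j_mz^m$ with $j_0\in B$ and $f(j)\equiv z^m \bmod z^{m+1}$.

**Theorem B.** If the closed ball $B$ is admissible for $f$, then
$$HF^k(f,B,m)\cong H_c^{\,k+n(2m+1)}(\mathcal X_m(B);\mathbb Z).$$
For an arbitrary germ $f$, possibly non-isolated or non-reduced, every sufficiently small ball about $0$ is admissible and satisfies $H_c^*(\mathcal X_m(B))\cong H^*_c(\mathcal X_m)$.

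**Corollary C.** For isolated singularities, all the graded groups $H^*_c(\mathcal X_m;\mathbb Z)$ are

1. invariants of the embedded contact type of the link;
2. constant in $\mu$-constant families.

The multiplicity is the least $m$ with $\mathcal X_m\ne\emptyset$, and the dimensions of the $\mathcal X_m$ determine the log canonical threshold [ELM]. So (1) strengthens the main theorem of [M1], and (2) strengthens the equimultiplicity theorem of [FP]. I do not prove the further prediction of [BBLN] that the two spectral sequences are isomorphic.

### Method

We rewrite Floer's equation as a semilinear equation in $\mathbb C^{n+1}$ for which $f(u)$ satisfies a linear equation. Taking $m$-jets of solutions on the plane gives a chain map in the spirit of [PSS] and [M2]. The main new ingredient is a map in the opposite direction, defined by solutions with a pole of order at most $m$ at infinity. Both composites can be computed by explicit homotopies.

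We use the standard Fredholm, gluing and orientation theory of Floer's equation, including its coupling to gradient lines [FH, FHS, PSS, Sa2]. The a priori estimates it requires are proved below.

## 2. Floer's equation in the ambient space

Put $N=n+1$. Let $B_R\subset\mathbb C^N$ be the closed ball of radius $R$, and rescale so that $B=B_1$. Let $\langle\ ,\ \rangle$ be the real inner product and $\lambda$ the standard radial Liouville form.

At a regular point $x$ of $f$, let $\Pi_x$ be the orthogonal projection onto $T_x=\ker df_x$. Let $\nu(x)\perp T_x$ be the vector with $df(\nu)=1$.

We call $B$ **admissible** if there are $c,d\in(0,\frac1{10})$ and $\delta>0$ such that $f$ is holomorphic near $B_{1+5d}$ and
$$|\Pi_xx|\ge c\qquad\text{whenever } \big||x|-1\big|\le5d \text{ and } 0<|f(x)|\le\delta. \tag{1}$$

Small balls are admissible for every germ. Indeed, $f^{-1}(0)$ has a Thom $a_f$ stratification [HL], and small spheres are transverse to its strata. A sequence violating (1) would accumulate at a point $x$ orthogonal to its own stratum, which is impossible.

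On the cylinder $\mathbb R\times\mathbb R/2\pi\mathbb Z$, put $z=e^{s+it}$ and $D=\partial_s+i\partial_t$. Write $\bar u(s)$ for the mean of $u(s,\cdot)$.

**Lemma 1.** There is a constant $C_0$ such that $|u-\bar u|\le C_0\sup|Du|$ for every bounded smooth map $u$ from the cylinder to $\mathbb C^N$.

*Proof.* The Fourier coefficients satisfy $u_k'-ku_k=(Du)_k$, which has a unique bounded solution for $k\neq0$. Hence $u-\bar u=\Gamma*Du$, where $2\pi\Gamma=1/(z-1)$ for $s>0$ and $2\pi\Gamma=z/(z-1)$ for $s<0$. This kernel is integrable. ∎

Fix
$$\theta=\min(d/10,\ c^2/12),\qquad 0<\eta\le\min\big(c^2/16,\ \theta/(24C_0)\big).$$
The Łojasiewicz gradient inequality says that $|f|^{\gamma}\le C|df|$ near $f^{-1}(0)$ for some $\gamma<1$. So we may shrink $\delta$ until
$$(2m+1)|f|\,|\nu|\le\eta^2\quad\text{on } B_{1+5d}\cap\{0<|f|\le\delta\}. \tag{2}$$

A **profile** consists of:

- smooth functions $a(s)\in[0,1]$ and $\sigma(s)$, with $|\sigma'-1|\le2a$;
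- a closed, rotation-invariant *active region* $A\supset\operatorname{supp}a$;
- a Hamiltonian $H=\eta|x|^2/2+h_{s,t}(x)$ with $|\nabla h|<\eta^2$.

Put $\zeta=e^{\sigma(s)+it}$ and $p=\zeta^m$. We require $|p|\le\delta/2$ on $A$. Our equation is $Du=Y(u)$, where $Y=0$ off $A$ and
$$Y(u)=-a\,\Pi_u\nabla H+\Big(m(\sigma'-1)f(u)-\frac a2\big(f(u)-p\big)\Big)\nu(u)\quad\text{on }A. \tag{3}$$
Put $g=f(u)/p-1$. A **solution** is always required to satisfy
$$|u|\le1+3d\quad\text{and}\quad|g|\le\tfrac12\qquad\text{on }A. \tag{4}$$

By (2) and (4),
$$|Y(u)+a\eta\,\Pi_uu|\le2a\eta^2,\qquad |Y(u)|\le3a\eta. \tag{5}$$
Applying $df$ to the equation and using $Dp=m(\sigma'-1)p$ gives
$$Dg=-\tfrac a2\,g \tag{6}$$
wherever $u$ takes values in the domain of $f$.

**Lemma 2.** Let $u$ be a solution. On any circle in $A$ where $|u-\bar u|\le\theta$ and $|\bar u|\ge1-4d$, we have $(|\bar u|^2)'\le-c^2\eta a$. Consequently, if $|u-\bar u|\le\theta$ throughout $A$, then:

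1. $|\bar u|\le1-4d$ everywhere, if $a=1$ near $s=-\infty$;
2. $|\bar u|\le\max(|u(0)|,1-4d)$ everywhere, if $u$ extends over $z=0$.

*Proof.* On such a circle (1) applies. By (5),
$$\langle Y,\bar u\rangle=\langle Y,u\rangle+\langle Y,\bar u-u\rangle\le a(-c^2\eta+4\eta^2+3\eta\theta)\le-\tfrac12c^2\eta a.$$
The derivative $\bar u'$ is the mean of $Y$, which gives the inequality. Off $A$ we have $\bar u'=0$, so the second consequence follows. If the first failed, $|\bar u|$ would be unbounded as $s\to-\infty$. ∎

A **cylinder profile** is one with $|\sigma'|\le1$ and $|p|\le\delta/2$ everywhere, and with $a=1$ and $\sigma,h$ independent of $s$ near each end.

**Lemma 3.** Solutions for a cylinder profile satisfy $g=0$ and $|u|<1-3d$.

*Proof.* By (4) and the maximum principle, $|u|\le1+3d$ everywhere. Lemmas 1 and 2 then give the bound on $u$. By (6), $\exp(\frac12\int_0^sa)\,g$ is holomorphic on $\mathbb C^*$. It is $O(|z|^{1/2})$ at both $0$ and $\infty$, so it vanishes. ∎

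For a cylinder profile the equation therefore reads
$$f(u)=p,\qquad \Pi_u(Du+a\nabla H)=0. \tag{7}$$
This is Floer's equation for sections of the fibration $f$ pulled back by $p$, with its symplectic connection.

Take $a\equiv1$, with $\sigma$ and $h$ independent of $s$. Then (7) is the fixed point Floer equation for $m$-fold parallel transport around $|f|=e^{m\sigma}$, perturbed by $H$. Call its $s$-independent solutions *orbits*.

For generic $h$, the orbits are nondegenerate and the trajectories are regular [FHS, Theorem 5.1]. The proof of that theorem is local along solutions, which by Lemma 3 stay in a compact set.

Let $CF_*$ be the resulting complex. It is graded by $\deg=-CZ$ with respect to $dx/df$, and its differential counts trajectories from $s=-\infty$ to $s=+\infty$. Define
$$HF^*(f,B,m)=H^*(\operatorname{Hom}(CF_*,\mathbb Z)).$$

Cylinder profiles with given ends form a nonempty convex set, and they can be concatenated. Lemma 3 confines all their solutions. By the usual argument, **every regular cylinder profile induces an isomorphism on Floer homology.**

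## 3. A Morse complex for the contact locus

Let $V$ be the space of polynomials $j=j_0+\dots+j_mz^m$ with coefficients in $\mathbb C^N$. Put $\|j\|^2=\sum_{k\ge1}|j_k|^2$. Let $F(j)$ be the Taylor polynomial of degree at most $m$ of $f(j(z))-z^m$, and $|F(j)|$ the Euclidean norm of its coefficient vector. Thus
$$X:=\mathcal X_m(B)=\{|j_0|\le1,\ F(j)=0\}.$$

The set $X$ is globally subanalytic. By Hardt triviality [vdD, Ch. 9], the proper function $\|j\|$ on $X$ is a trivial fibration over some ray $[R_*,\infty)$. Hence $H^*_c(X\cap\{\|j\|<R\})\to H_c^*(X)$ is an isomorphism for $R\ge R_*$.

A **block** is a set
$$P=\{|j_0|\le1,\ |F(j)|\le\varepsilon,\ \|j\|\le R\},\qquad R\ge R_*,$$
where $\varepsilon$ is so small that $|F|^2$ has no critical value in $(0,\varepsilon^2]$ on any stratum of the product of balls $\{|j_0|\le1,\|j\|\le R\}$. Such $\varepsilon$ exist by analyticity.

A block is a compact manifold with corners. Call $P^-=P\cap\{\|j\|=R\}$ its *exit face*, and the faces $|j_0|=1$ and $|F|=\varepsilon$ its *entrance faces*. Decreasing $\varepsilon$ gives a deformation retract of the pair $(P,P^-)$. By continuity of Čech cohomology,
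$$H^*(P,P^-)\cong H^*_c(X\cap\{\|j\|<R\})\cong H_c^*(X). \tag{8}$$

Choose a Morse–Smale negative gradient field on $P$ that points strictly outward along the exit face and strictly inward along the entrance faces. Its Morse complex $C_*(P)$ computes $H_*(P,P^-)$ [Sa1]. The union of its unstable manifolds $W^u(y)$ is compact and misses the entrance faces. The union of its stable manifolds $W^s(y)$ is compact and misses the exit face.

Let $P_0,P_1$ be blocks with $R_0>R_1$ and $\varepsilon_0<\varepsilon_1$. For generic fields, counting $W^u(y_0)\cap W^s(y_1)$ defines a chain map
$$\iota:C_*(P_0)\to C_*(P_1).$$
This is the Morse-theoretic description of the map $P_0/P_0^-\to P_1/P_1^-$ that collapses $\{\|j\|\ge R_1\}$. Under (8) it induces the identity of $H_c^*(X)$. Hence **$\iota$ is a quasi-isomorphism.**

For $\rho\le\frac14$, say that $P$ is **adapted to $\rho$** if $R>2m\rho^{-m}$ and $(m+1)\varepsilon\le\rho^{m+1}$. In that case:

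**(P1)** The $m$-jet of a holomorphic map $\{|z|\le\rho\}\to B_2$ has $\|j\|<R$, by Cauchy's estimates.

**(P2)** For $j\in P$ and $|z|\ge\rho$, we have $|z^{-m}F(j)(z)|\le\rho$.

## 4. Four moduli problems

Make the following choices, in this order.

1. A radius $\rho_1\le\frac14$ with $(e\rho_1)^m\le\delta/2$, and a block $P_1$ adapted to $\rho_1$.
2. A radius $r\le\rho_1/2$ such that $|j(z)-j_0|\le\theta/8$ for all $j\in P_1$ and $|z|\le r$.
3. A sufficiently small radius $\rho_0<r/3$. Constants in $O(\cdot)$ in this section depend only on earlier choices.
4. A block $P_0$ adapted to $\rho_0/e$, with $R_0>R_1$ and $\varepsilon_0<\varepsilon_1$.

Let $CF^{(0)}$ and $CF^{(1)}$ be Floer complexes at the levels $\sigma=\log\rho_0-\frac12$ and $\sigma=\log\rho_1+\frac12$. Each profile below uses the $h$ of the corresponding level.

Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,0]$, equals $1$ on $[1,\infty)$, and has $\int_0^1\chi=\frac12$. All profiles in this section have $\sigma'=1-a$. Thus $\zeta$ is a holomorphic coordinate on each component of the complement of $A$.

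On a boundary circle of $A$, define the **jet** of $u$ to be the part of its Fourier series in $\zeta$ of degrees $0,\dots,m$. This is an element of $V$.

**Discs** of radius $\rho\in\{\rho_0/e,\rho_1\}$. Take $a=\chi(s-\log\rho)$, $A=\{|z|\ge\rho\}$, and $\zeta=z$ off $A$. We require $u$ to extend holomorphically over $0$.

**Caps.** Take $a=\chi(\log\rho_0-s)$, $A=\{0<|z|\le\rho_0\}$, and $\zeta=z$ off $A$. We require $u$ to have a pole of order at most $m$ at $\infty$.

**Spheres** of length $\ell\ge0$. Take
$$a=\chi(\log\rho_0-s)\,\chi(s-\log\rho_0+\ell),\qquad A=\{e^{-\ell}\rho_0\le|z|\le\rho_0\},$$
with $\zeta=z$ for $|z|\ge\rho_0$. We require $u$ to be holomorphic at $0$ and to have a pole of order at most $m$ at $\infty$. There are two jets, $j^{\rm in}$ and $j^{\rm out}$.

Since $\int_A(1-a)\,ds\le1$, the inner circle has $|\zeta|\ge\rho_0/e$. As $\ell\to\infty$, the profile breaks into a disc of radius $\rho_0/e$ and a cap.

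**Coupled pairs** with parameter $\tau\in[0,1]$. The unknowns are a map $v$ with the cap profile and a map $w$ with the disc profile of radius $\rho_1$. Both satisfy (4) and the respective conditions at $\infty$ and $0$.

Let $v_-$ be the part of degree $<0$ of the Fourier series of $v$ on $|z|=\rho_0$, extended holomorphically outward. Let $w_+$ be the part of degree $>m$ of $w$ on $|z|=\rho_1$, extended holomorphically inward. Let $\psi(s)$ be a cutoff equal to $0$ for $|z|\le2\rho_0$ and to $1$ for $|z|\ge3\rho_0$. The equations are
$$Dv=Y(v)-\tau\psi'w_+,\qquad Dw=Y(w)+\tau\psi'v_-,\qquad j(v)=j(w)=:j. \tag{9}$$
On the neck $\rho_0\le|z|\le\rho_1$ they give
$$v=v_-+j+\tau(1-\psi)w_+,\qquad w=\tau\psi v_-+j+w_+.$$
Consequently the following map is smooth:
$$U=\begin{cases}v+(1-\tau)w_+,&|z|\le\rho_0,\\ v_-+j+w_+,&\rho_0\le|z|\le\rho_1,\\ w+(1-\tau)v_-,&|z|\ge\rho_1.\end{cases} \tag{10}$$

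At $\tau=0$, a coupled pair is a cap and a disc with the same jet. At $\tau=1$, formula (10) is a bijection onto the solutions for the cylinder profile
$$a=\chi(\log\rho_0-s)+\chi(s-\log\rho_1),\qquad \zeta=z\text{ on the neck}. \tag{11}$$
Its inverse is given by Laurent expansion on the neck.

**Proposition 4.** If $\rho_0$ is small enough, then in each case below $|u|\le1+d$ and $|g|\le\frac14$ on the active regions. Moreover:

- **(a)** Let a disc have jet in $P_0$ (radius $\rho_0/e$) or in $P_1$ (radius $\rho_1$). Then the jet is not on the exit face.
- **(b)** Let a cap have jet in $P_1$. Then the jet is not on an entrance face.
- **(c)** Let a sphere have $j^{\rm in}\in P_0$, $|j^{\rm in}_0|<1$ and $j^{\rm out}\in P_1$. Then $j^{\rm in}$ is not on the exit face of $P_0$, and $j^{\rm out}$ is not on an entrance face of $P_1$.
- **(d)** The jet of any coupled pair lies in the interior of $P_1$.

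*Proof.* In case (c), write $j=j^{\rm out}$.

*Step 1: bounds on $u$, $j_0$ and $\|j\|$.*

In (a), $u$ is bounded, so Lemma 1 and (5) give $|u-\bar u|\le\theta/8$.

In (b) and (c), apply Lemma 1 to the bounded map $u-(j-j_0)$. The choice of $r$ then gives $|u-\bar u|\le\theta/4$ on $A$.

In these three cases Lemma 2 yields $|u|\le1+d$ on $A$. In (b) and (c) it also yields $|j_0|<1$. The assertions about exit faces follow from the maximum principle and (P1).

In (d), $U$ is bounded and $|DU|\le3\eta$, so $|U-\bar U|\le\theta/8$. Its Laurent coefficients on the neck therefore satisfy
$$|c_k|\le\tfrac\theta8\rho_1^{-k}\quad(k>0),\qquad |c_k|\le\tfrac\theta8\rho_0^{-k}\quad(k<0). \tag{12}$$
Thus $\|j\|<R_1$. Also $w_+=O(\rho_0)$ on $|z|\le\rho_0$, and $v_-=O(\rho_0)$ on $|z|\ge r$.

On their active regions, $v$ and $w$ have mean $\bar U$ and lie within $\theta$ of it. On the neck, $\bar U=j_0$. So the argument of Lemma 2 applies to $\bar U$ and gives $|\bar U|\le1-4d$. This bounds $v$, $w$ and $j_0$.

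*Step 2: the bound on $g$ in (a).*

By (6), $G=\exp(\frac12\int_{-\infty}^sa)\,g$ is holomorphic on $\mathbb C^*$. It is $O(|z|^{1/2})$ at infinity, so it has no terms of positive degree. Near $0$ it equals $z^{-m}(f(u)-z^m)$. Hence $G=z^{-m}F(j)$. By (P2), $|g|\le|G|\le\frac14$ on $A$.

*Step 3: bounds on $g$ and $F(j)$ in (b), in (c), and for $v$ in (d).*

In (b) and (c), put $\gamma=j$. In (d), put $\gamma=j+\tau w_+$, and let $u$ be $v$ on $|z|\le\rho_0$, continued holomorphically by $v_-+\gamma$.

In every case $\gamma$ is holomorphic on $|z|\le r$, has $m$-jet $j$, and satisfies $|\gamma|\le1+d$. In (d) the last bound comes from (12).

On $\rho_0\le|z|\le r$, the difference $u-\gamma$ has only terms of negative degree. It has modulus at most $4$ on the inner circle, so
$$|u-\gamma|\le4\rho_0/|z|. \tag{13}$$
By the maximum principle, $u$ maps $\{0<|z|\le r\}$ into $B_{1+3d}$. So (6) holds there.

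Put $\Lambda(s)=\int_s^\infty a$, so that $\zeta=e^\Lambda z$. The function $G=e^{-\Lambda/2}g$ is holomorphic on $0<|z|\le r$. Write $G=G_0+G_+$, where $G_+$ collects the terms of positive degree.

In (b) and (d), $G\to0$ as $z\to0$, so $G_0=0$.

In (c), put $\Lambda_0=\Lambda(-\infty)$ and $\hat z=e^{\Lambda_0}z$. Expanding at $0$ gives
$$G_0=e^{-\Lambda_0/2}\,\hat z^{-m}F(j^{\rm in})(\hat z).$$
On and outside the inner circle, $|\hat z|\ge\rho_0/e$. Since $\Lambda\le\Lambda_0$, (P2) gives $e^{\Lambda/2}|G_0|\le\rho_0$ there.

In all cases, $G=g=O(1)$ on $|z|=r$. The Schwarz lemma gives $G_+=O(|z|)$. On $A$ we have $e^{\Lambda/2}|z|\le|\zeta|\le\rho_0$. Therefore
$$g=e^{\Lambda/2}(G_0+G_+)=O(\rho_0)\quad\text{on }A,$$
uniformly in $\ell$ and $\tau$.

On $|z|=r$, (13) gives
$$f(\gamma)-z^m=z^mG_++O(\rho_0).$$
Taking Fourier coefficients of degree at most $m$ yields
$$|F(j)|=O(\rho_0). \tag{14}$$
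In particular, $|F(j)|<\varepsilon_1$.

*Step 4: the bound on $g$ for $w$ in (d).*

Let $u$ be $w$ on $|z|\ge\rho_1$, continued inward to $|z|=r$ by $\tau v_-+j+w_+$. It maps into $B_{1+3d}$, by (12) and the maximum principle.

As in Step 2, $G=\exp(\frac12\int_{-\infty}^sa)\,g$ is holomorphic on $|z|\ge r$ and has no terms of positive degree. On $|z|=r$,
$$G=z^{-m}\big(f(j+w_+)-z^m\big)+O(\rho_0).$$
The part of nonpositive degree of the first summand is $z^{-m}F(j)$. By (14), all Fourier coefficients of $G$ on $|z|=r$ are uniformly $O(\rho_0)$. Summing a geometric series gives $|g|\le|G|=O(\rho_0)$ for $|z|\ge\rho_1\ge2r$. ∎

## 5. Proof of Theorem B

Our equations differ from the usual ones in two ways. The zero-order term is not a gradient, and (9) contains compact linear terms. We first check that the standard theory applies.

**Compactness.** Solutions are bounded on $A$. The maximum principle, applied to $z^{-m}u$ near a pole, bounds them on compact sets off $A$. By (5) and elliptic estimates, all derivatives are bounded as well, with constants depending on the choices in §4. So there is no bubbling.

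Let $I$ be an $s$-interval on which the profile is independent of $s$, with $a=1$. By (6), the Fourier coefficients of $g$ on $I$ are multiples of $e^{(k-1/2)s}$. Hence $\iint_{I\times S^1}|g_s|$ is bounded independently of $I$.

The action $\mathcal A(s)=\int u(s,\cdot)^*\lambda-\int H\,dt$ is bounded, and
$$\mathcal A'=\int\langle u_s,-iu_t-\nabla H\rangle\,dt .$$
The vector $-iu_t-\nabla H-u_s$ is bounded and normal to the fibre. The normal component of $u_s$ is $pg_s\nu$. Therefore
$$\mathcal A'=\int|u_s|^2\,dt+O\Big(\int|g_s|\,dt\Big).$$
This gives a uniform energy bound on $I$. As usual, solutions converge to orbits at cylindrical ends, and sequences converge up to breaking. By Lemma 3, the pieces that break off are Floer trajectories of §2.

**Linearization.** Along an orbit or trajectory, (6) shows that the linearized operator is block triangular for $\mathbb C^N=T_u\oplus\mathbb C\nu$. Its diagonal blocks are the usual linearized Floer operator and the invertible complex-linear operator $D+m+\frac12$.

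Thus the limiting operators at orbits are invertible, and regular Floer trajectories are regular in $\mathbb C^N$. Rescaling the normal coordinate makes the off-diagonal block arbitrarily small. The standard proofs of the Fredholm property, exponential decay and gluing therefore apply. A map with a pole is treated as a section of $\mathcal O(m\infty)^N$.

**Index.** Along an orbit $x$, choose a frame of $T_x$ on which $dx/df$ has winding number zero. Together with $\nu$, it is homotopic to the constant frame of $\mathbb C^N$. So the index of the cap problem is the sum of the indices of the two blocks.

The normal block allows the modes $k>m$ at $0$ and $k\le m$ at $\infty$, so it has index $0$.

By additivity under gluing, the tangential block has index $\deg x$ plus a constant. For the model $D+\eta$ on $\mathbb C^n$, the degree is $-n$, and the modes $1,\dots,m$ give index $2nm$. Hence the cap problem has index
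$$i(x)=\deg x+n(2m+1). \tag{15}$$
Spheres have index $\dim_{\mathbb R}V$, so discs asymptotic to $x$ have index $\dim_{\mathbb R}V-i(x)$.

**Transversality.** Add to the equations small smooth terms $E(s,t,u)$. They are supported within a fixed distance of the boundary circles of $A$ and, for (9), of the neck. They may depend on the parameters, compatibly with breaking.

The universal linearized operator is onto, by unique continuation. It remains onto when the jets are included, because any jet is realized by a variation supported near its circle. By Sard–Smale, all moduli spaces used below are regular for generic $E$.

For (11), a generic $s$-dependent change of $h$ suffices, since the normal operator (6) is invertible. We use such a perturbation at $\tau=1$.

For small $E$, the inequalities (4) remain strict on these moduli spaces, and the jets still avoid the faces excluded in Proposition 4. Otherwise, let $E\to0$ and take a limit centred at the offending point or circle. The limit is an unperturbed disc, cap, sphere, coupled pair or Floer trajectory. It contradicts Proposition 4 or Lemma 3. The hypothesis $|j_0^{\rm in}|<1$ survives in the limit because $j^{\rm in}$ will lie in the compact union of unstable manifolds.

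**Orientations.** Close the cylindrical ends by gluing on disc or cap operators. Then deform the zero-order terms to zero and use the complex orientation. This is the usual construction of coherent orientations. It includes (9), whose coupling terms are complex linear.

The identification (10) is complex linear too, so it respects these orientations. On Floer trajectories they are the usual ones, since the normal block is complex linear and invertible. Below we suppress signs that depend only on degrees.

**The chain maps.** Grade the Floer complexes by $i(x)$. Define
$$C_*(P_0)\xrightarrow{\ \alpha_0\ }CF^{(0)}\xrightarrow{\ \beta\ }C_*(P_1)\xrightarrow{\ \alpha_1\ }CF^{(1)}$$
as follows.

- The coefficient of $x$ in $\alpha_k(y)$ counts discs asymptotic to $x$ with jet in $W^u(y)$.
- The coefficient of $y$ in $\beta(x)$ counts caps asymptotic to $x$ with jet in $W^s(y)$.

By Proposition 4(a,b), these jets stay away from all faces of the blocks. So the one-dimensional moduli spaces end only in Morse or Floer breaking, and the three maps are chain maps of degree zero.

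**The composite $\beta\alpha_0$.** Consider spheres of any length $\ell\ge0$ with $j^{\rm in}\in W^u(y_0)$ and $j^{\rm out}\in W^s(y_1)$. By Proposition 4(c), no ends arise from (4) or from the faces.

At $\ell=0$, a sphere is a polynomial $u=j^{\rm in}=j^{\rm out}$. Every element of $P_0\cap P_1$ occurs. Indeed, (4) holds for it by the choice of $r$ and the estimate of Step 3. So the count at $\ell=0$ is $\iota$.

The count at $\ell=\infty$ is $\beta\alpha_0$. The remaining ends are Morse breakings, which give a chain homotopy
$$\beta\alpha_0\simeq\iota.$$

**The composite $\alpha_1\beta$.** Consider a cap $v$, a disc $w$ of radius $\rho_1$, and a flow segment in $P_1$ of length $T\ge0$ from $j(v)$ to $j(w)$.

A segment can meet an entrance face only at its initial point, and the exit face only at its final point. By Proposition 4(a,b), it therefore stays in the interior.

The count at $T=\infty$ is $\alpha_1\beta$. At $T=0$ we obtain exactly the coupled pairs with $\tau=0$, by Proposition 4(d). Now let $\tau$ run from $0$ to $1$. By Proposition 4(d), the only further ends are Floer breakings.

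Hence $\alpha_1\beta$ is chain homotopic to the continuation map of the profile (11). That map is a quasi-isomorphism by §2.

**Conclusion.** The map $\beta$ is both surjective and injective on homology. The complexes are free and finitely generated, so $\beta$ is a chain homotopy equivalence. Dualizing and using (8) and (15) gives the isomorphism in Theorem B.

Finally, let $B$ be a sufficiently small ball about $0$. Hardt triviality for the function $|j_0|$ identifies $\mathcal X_m(B)\setminus\mathcal X_m$ with a product $(0,1]\times Z$. Its compactly supported cohomology vanishes. Thus $H^*_c(\mathcal X_m(B))\cong H_c^*(\mathcal X_m)$. ∎

## 6. Proof of Theorem A

Suppose that $f^{-1}(0)$ is smooth near $\partial B$ and transverse to it. Then $B$ is admissible. We recall the symplectic monodromy of the Milnor tube; see [FP, §5].

For small $d$, put $S=f^{-1}(0)\cap\{1-5d\le|x|\le1\}$. Choose a retraction $\pi$ onto $S$ that preserves $|x|$ and such that $(\pi,f)$ trivializes the collar $\{|f|\le\delta,\ 1-5d\le|x|\le1\}$.

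Using a cutoff in $|x|$, interpolate between $\lambda$ on $B_{1-d}$ and $\pi^*\lambda$ near $\partial B$. For small $\delta$, the resulting form $\lambda'$ is a Liouville form on each smooth fibre. Its parallel transport around a small circle is $\phi$.

Choose a fibrewise $d\lambda'$-compatible almost complex structure $J$. We take $J=i$ on $B_{1-d}$, and near $\partial B$ we take the pullback of a cylindrical structure on $S$.

Choose also a function $K$ equal to $|x|^2/2$ on $B_{1-d}$. On the collar, let $K$ be pulled back from a function on $S$ that has no critical points and equals the Liouville coordinate plus a constant near $\partial B$. This is possible because both functions increase along the Liouville flow of $S$.

Floer cohomology is invariant under Hamiltonian isotopies with small positive slope at the boundary [Se, U]. So for small $\eta$, the group $HF^*(\phi^m,+)$ is computed by the data $(\lambda',J,\eta K+h)$ over the loop $p$. Here $h$ is generic and supported in $B_{1-d}$, with $|\nabla h|<\eta^2$. On $B_{1-d}$ the Floer equation for these data is (7).

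**Proposition 5.** For small $\eta$, and $\delta$ satisfying (2), all orbits and trajectories of these data lie in $B_{1-3d}$. Hence $HF^*(\phi^m,+)\cong HF^*(f,B,m)$.

*Proof.* By (2), orbits have speed $O(\eta)$. So their diameters and actions are $O(\eta)$.

Suppose an orbit has $|\bar x|>1-4d$. It then lies within $O(\eta)$ of a point of the collar. Its velocity is $\eta X_K+O(\eta^2)$, where $X_K$ is the Hamiltonian vector at that point. Since $|X_K|$ is bounded below, the orbit cannot close up. Thus all orbits have $|\bar x|\le1-4d$.

Trajectories have energy $O(\eta)$. Extend $J$ to the ambient tangent bundle of the tube, by $i$ on $B_{1-d}$ and on normal lines. Then
$$|u_s+J(u)u_t|=O(\eta),$$
and $\iint|du|^2=O(\eta)$ on strips of bounded length.

We claim that every loop $u(s,\cdot)$ has diameter at most $\theta$ when $\eta$ is small. Fix $\theta'\le\theta$ so small that $J$ is nearly constant on sets of diameter $4\theta'$. Suppose the claim fails along a sequence $\eta\to0$.

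For each trajectory in the sequence, let $\varrho\in(0,\pi]$ be the infimum of the radii of discs in $\mathbb R^2$ whose image has diameter greater than $\theta'$. Take such a disc of radius less than $2\varrho$, and rescale by $\varrho$ about its centre.

The rescaled maps have oscillation at most $4\theta'$ on the disc of radius $4$. By the Calderón–Zygmund estimate, they are bounded in $W^{1,4}$ on the disc of radius $3$. So a subsequence converges uniformly. The limit is nonconstant, but the Dirichlet integrals tend to zero. This contradiction proves the claim.

The inequality of Lemma 2 therefore applies whenever $1-4d\le|\bar u|\le1-2d$. Since $|\bar u|\le1-4d$ at $s=-\infty$, this bound holds for all $s$. So $u$ lies in $B_{1-3d}$. Together with Lemma 3, this shows that the two complexes coincide. ∎

Theorem B and Proposition 5 prove Theorem A. ∎

McLean [M1] uses the open book on the sphere rather than the tube. The next lemma shows that this gives the same groups.

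**Lemma 6.** For an isolated singularity, the monodromies of the tube and of the Milnor open book are isotopic as abstract contact open books. The grading induced from the sphere corresponds to $f\,dx/df$.

*Proof.* Let $B$ be a small ball, rescaled to radius $1$. Put $b=\log|f|$, $v=|x|^2/2$ and $\omega=d\lambda$. On a level set of $\arg f$, the form $\Omega=db\wedge\omega^n$ is a volume form, and the kernel of $\omega$ is spanned by $\nabla b$. Hence
$$dv\wedge\omega^n=q_1\Omega,\qquad n\,db\wedge dv\wedge\lambda\wedge\omega^{n-1}=q_2\Omega,$$
where $q_1=\langle x,\nabla b\rangle/|\nabla b|^2$ and $q_2=|\Pi_xx|^2/2$.

By [Mi, Lemma 4.3], $q_1>0$ wherever $q_2=0$. Fix a small $\epsilon>0$. For large $C$ we then have $q_1+Cq_2>0$ on $B\cap\{|f|\ge\epsilon\}$. Put $\Theta=e^{C(v-b)}\lambda$. For $\kappa\in[0,1]$,
$$\big((1-\kappa)db+\kappa\,dv\big)\wedge(d\Theta)^n=e^{nC(v-b)}\,(1-\kappa+\kappa q_1+Cq_2)\,\Omega>0 .$$
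Thus $\arg f$ and $\Theta$ make each hypersurface
$$W_\kappa=\{x\in B:\ |f|\ge\epsilon,\ (1-\kappa)(b-\log\epsilon)+\kappa(v-\tfrac12)=0\}$$
a bundle of Liouville domains over the circle. All have the same boundary $\{|f|=\epsilon,\ |x|=1\}$, with the same fibrewise contact structure.

The hypersurface $W_0$ is the tube, and on it $C$ can be decreased to $0$.

The hypersurface $W_1$ is the sphere minus a neighbourhood of the link. The Milnor open book is adapted to a contact form $e^{-C'|f|^2}\lambda$ [CNP]. The condition that $d(e^k\lambda)$ be positive on the pages is convex in $k$. So $\Theta$ can be deformed to that form. This gives the isotopy.

Gradings are determined by their restrictions to meridians of the link, since these generate $H_1(W_\kappa)$. The meridians lie in the common boundary. Along one of them, the vertical bundle is the contact distribution of the link plus a trivial complex line.

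On the resulting constant frame, $f\,dx/df$ has winding number $1$. So does the grading from the sphere, because the outward normal of the page turns once around the binding. ∎

## 7. Proof of Corollary C

**(1)** By finite determinacy we may take the germs to be polynomials. McLean proves that polynomials with isolated singularities and embedded contactomorphic links have isomorphic graded groups $HF^*(\phi^m,+)$ for all $m$ [M1, Appendix B]. Apply Lemma 6 and Theorem A.

**(2)** Let $f_\tau$ be a continuous family of holomorphic functions near $0$, with $f_\tau(0)=0$ and constant finite Milnor number at $0$. It suffices to prove local constancy.

Let $B$ be a Milnor ball for $f_0$, and let $\delta$ be small. For $\tau$ near $0$, conservation of the Milnor number shows that $f_\tau$ has no critical point in $B\setminus\{0\}$.

Along the linear interpolation from $f_0$ to $f_\tau$, there are no critical values of modulus $\delta$. The fibres over the disc of radius $\delta$ remain transverse to $\partial B$. So the graded monodromies of $f_0$ and $f_\tau$ in $B$ are isotopic, and their iterates have isomorphic Floer cohomology [M1, Appendix B].

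Since $f_\tau$ has no nonzero critical value, its circle can be shrunk. Proposition 5 and Theorem B then give
$$H_c^*(\mathcal X_m(f_0))\cong H^*_c(\mathcal X_m(f_\tau;B)).$$

Put $Z=f_\tau^{-1}(0)\cap B$. It has the cohomology of the tube $\{|f_\tau|\le\delta\}\cap B$. That tube is diffeomorphic to the contractible Milnor tube of $f_0$. Hence $H^*_c(Z\setminus\{0\})=0$.

The map $j\mapsto j_0$ makes $\mathcal X_m(f_\tau;B)\setminus\mathcal X_m(f_\tau)$ a locally trivial $\mathbb C^{nm}$-bundle over $Z\setminus\{0\}$. To see this, use $f_\tau$ as a local coordinate. So this complement also has vanishing compactly supported cohomology. Therefore
$$H^*_c(\mathcal X_m(f_\tau;B))\cong H^*_c(\mathcal X_m(f_\tau)).\qquad∎$$
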